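\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{{\cal H}^1}
\newcommand{\curl}{\mathop{\rm curl}}
\newcommand{\dv}{\mathop{\rm div}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ }
\newcommand{\ctd}{\hfill$\Box$\medskip}

\title{\bf\large Representability Criterion for the Density\\
and the Current of $N$ Electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $N$-representability problem of current-density functional theory: to describe the pairs $(\rho,j)$ that are the density and the paramagnetic current of an $N$-electron state with finite kinetic energy. We prove that these are exactly the pairs with $\rho\ge0$, $\int\rho=N$, $\sqrt\rho\in W^{1,2}$, $|j|^2/\rho\in L^1$, and $\curl j$ in the Hardy space $\Hy(\R^3)$. For $N\ge2$ the state can be taken pure. The least kinetic energy is determined up to absolute constants. One step in the construction of the state uses the Dubovitskii--Milyutin theorem on approximate separation of cones. We give two examples and deduce a multiplier rule for the constrained search.

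\smallskip
Keywords: $N$-representability, paramagnetic current, density matrix, convex cone, approximate separation, mixed constraint, Hardy space.
\end{abstract}

\section{Introduction}

Consider the following problem for a normalized antisymmetric wave function $\Psi\in W^{1,2}(\R^{3N},(\C^2)^{\otimes N})$ of $N$ electrons:
\begin{gather}
T(\Psi):=\int|\nabla\Psi|^2\ \to\ \inf,\label{1}\\
N\int|\Psi(x,x_2,\dots,x_N)|^2\dd x_2\cdots{\rm d}x_N=\rho(x),\label{2}\\
N\im\int\langle\Psi,\nabla_x\Psi\rangle(x,x_2,\dots,x_N)\dd x_2\cdots{\rm d}x_N=j(x).\label{3}
\end{gather}
Here the {\it density} $\rho\ge0$, $\int\rho=N$, and the {\it paramagnetic current} $j\in L^1(\R^3,\R^3)$ are given. We call this {\it Problem R}. One may also admit {\it ensembles}, i.e.\ countable families of wave functions with probability weights, for which the left hand sides of (\ref{1})--(\ref{3}) are averaged.

The {\it $N$-representability problem} asks for which data Problem R has an admissible element. The answer is the domain of the universal functional of Vignale and Rasolt \cite{VR}, on which density functional theory in a magnetic field is based; see the survey \cite{LLS2}. If condition (\ref{3}) is dropped, the answer is classical: $\sqrt\rho\in W^{1,2}$ (Harriman \cite{Ha}, Lieb \cite{Li}). Condition (\ref{3}) ties $\Psi$ to its gradient at every point $x$. In the language of optimal control it is a mixed constraint, and a nonregular one, since it degenerates on the set $\{\rho=0\}$.

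Earlier works construct states explicitly from the velocity field $a=j/\rho$. Lieb and Schrader \cite{LS} found Slater determinants for all $N$ when $a$ is curl free. For general $a$ they did so for $N\ge4$, assuming smoothness and decay of $\curl a$, without an explicit energy bound. Gontier \cite{Go} extended their method to spin densities. Tellgren, Kvaal and Helgaker \cite{TKH} constructed ensembles under a weighted square integrability assumption on the derivatives of $a$; see also \cite{CLT}. All these conditions are only sufficient. As far as we know, no necessary and sufficient condition has been found, either for wave functions or for ensembles.

The goal of this paper is to give such a condition. We show that the infimum in Problem R, taken over ensembles or, for $N\ge2$, over wave functions, lies between two absolute multiples of
\begin{equation}\label{K}
K(\rho,j):=\int\Big(\rho^{5/3}+|\nabla\sqrt\rho|^2+\frac{|j|^2}{\rho}\Big)\dd x+\|\curl j\|_{\Hy}.
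\end{equation}
Nothing is assumed about the smoothness of the data or the zeros of $\rho$.

One step of the proof uses a separation theorem of Dubovitskii and Milyutin, in the form given to it by Dmitruk and Osmolovskii \cite{DO}. In that paper, exact separation of cones would produce a multiplier in $(L^\infty)^*$. The cones are therefore separated only approximately, by multipliers from $L^1$, and the resulting sequence is split into a regular and a singular part. We regard the unknown state as the multiplier of an operator inequality imposed on vector potentials. An exact multiplier would be a functional on the space of bounded operators, which need not be a density matrix. Approximate separation gives density matrices of finite rank instead, and their singular part turns out to carry no current. This produces a state with the right current. Its density is then corrected by means of tensor powers, which change the density and preserve the current.

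Several tools come from other sources. The necessity of the Hardy condition follows from the div--curl theorem of Coifman, Lions, Meyer and Semmes \cite{CLMS}, who also used duality to decompose $\Hy$ into div--curl products. Our Lemma~\ref{main} is a dual form of a theorem of Maz'ya and Verbitsky \cite{MV}; we include a proof, whose BMO part follows their idea. The treatment of the Pauli principle is modelled on Lewin, Lieb and Seiringer \cite{LLS1}. The pairing of orbitals in the last step is classical \cite{Co,Sm}.

Section~\ref{pre} collects the preliminary facts, and Section~\ref{sep} recalls the approximate separation theorem. In Section~\ref{res} we formulate the criterion and a multiplier rule that follows from it. Section~\ref{ex} contains two examples. The proofs occupy Sections~\ref{pr} and~\ref{mr}.

\section{Preliminaries}\label{pre}

By $c,C$ we denote positive absolute constants, which may change from line to line. Throughout, $\sigma=\sqrt\rho$. On the set $\{\rho=0\}$ the quotient $|j|^2/\rho$ is taken to be $0$ if $j=0$, and $+\infty$ otherwise. Other quotients $0/0$ are also read as $0$.

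\subsection{The Hardy space}

Let $\Hy\subset L^1$ be the real Hardy space on $\R^3$. For vector functions it is understood componentwise. We use three known facts.
\begin{itemize}
\item[(H1)] If $f,g$ are real functions with $\nabla f,\nabla g\in L^2$, then $\|\nabla f\times\nabla g\|_{\Hy}\le C\|\nabla f\|_2\|\nabla g\|_2$ \cite{CLMS}.
\item[(H2)] The dual of $\Hy$ is BMO. In particular, $|\int M\cdot\omega|\le C\|M\|_{\rm BMO}\|\omega\|_{\Hy}$ for bounded $M$ \cite{FS}.
\item[(H3)] A compactly supported function of class $L\log L$ with zero integral belongs to $\Hy$. A function from $\Hy$ that is nonnegative on an open set is locally of class $L\log L$ there \cite[Ch.~III, \S5.3]{St}.
\end{itemize}

\subsection{Fields and density matrices}\label{fields}

By a {\it field} we mean a function $\xi\in L^6(\R^3,E)$ with $\nabla\xi\in L^2$, where $E$ is a separable complex Hilbert space. Inner products are antilinear in the first argument. We set
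$$
j[\xi]=\im\langle\xi,\nabla\xi\rangle\in L^{3/2},\qquad T[\xi]=\int|\nabla\xi|^2 .
$$
The quantities $|\xi|^2$, $j[\xi]$, $T[\xi]$ are additive under direct sums of fields. Scalar fields form a Hilbert space $D$ with the norm $\|\nabla\varphi\|_2$. The set $C_c^\infty$ is dense in $D$, and $j[\cdot]:D\to L^{3/2}$ is continuous.

For real $f,g\in D$ we have $j[f+ig]=f\nabla g-g\nabla f$, whose curl is $2\nabla f\times\nabla g$. Summing (H1) over the components of a field, we get
\begin{equation}\label{curl}
\|\curl j[\xi]\|_{\Hy}\le C\,T[\xi].
\end{equation}

A field $\xi\in W^{1,2}$ defines a nonnegative trace class operator $\gamma[\xi]$ in $L^2(\R^3)$, its {\it density matrix}, by $\langle f,\gamma[\xi]f\rangle=|\int\bar f\xi|^2$. The quantities $|\xi|^2$, $j[\xi]$, $T[\xi]$ depend only on $\gamma[\xi]$, and do so linearly. For instance, $T[\xi]=\Tr(-\Delta\gamma[\xi])$.

An ensemble $(\Psi_\nu)$ with weights $p_\nu$ generates the field
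\begin{equation}\label{ens}
\xi(x)=\big(\sqrt{Np_\nu}\,\Psi_\nu(x,\cdot)\big)_\nu .
\end{equation}
Then $|\xi|^2$, $j[\xi]$, $T[\xi]$ are the density, current and kinetic energy of the ensemble, and $\gamma[\xi]$ is its spin-summed one-particle density matrix.

\subsection{A chain rule}

\begin{lemma}\label{chain}
Let $\Phi$ be a map between separable Hilbert spaces, positively homogeneous of degree one, and of class $C^1$ (over $\R$) outside the origin, with bounded differential. Set $\Phi'(0)=0$. If $\xi\in W^{1,2}_{\rm loc}$, then $\Phi(\xi)\in W^{1,2}_{\rm loc}$ and $\nabla\Phi(\xi)=\Phi'(\xi)\nabla\xi$. The map $\xi\mapsto\Phi(\xi)$ is continuous in $W^{1,2}$.
\end{lemma}

\Proof The map $\Phi$ is Lipschitz, so $\Phi(\xi)$ is absolutely continuous on almost all lines parallel to the axes. On such a line the formula is clear where $\xi\ne0$, and the derivatives of $\xi$ and $\Phi(\xi)$ vanish a.e.\ where $\xi=0$. If $\xi_n\to\xi$ in $W^{1,2}$ and a.e., then $\Phi'(\xi_n)\nabla\xi\to\Phi'(\xi)\nabla\xi$ in $L^2$ by dominated convergence. This gives the continuity. \ctd

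We also apply the lemma to homogeneous maps $\Phi(z,s)$ that are smooth only near a cone $\{|z|\le\mbox{const}\cdot s\}$ containing the values of the argument. Such a map is first multiplied by a cutoff function of $|z|/s$.

\section{An approximate separation theorem}\label{sep}

Let $Y$ be a normed space and $X=Y^*$. For a convex cone $P\subset Y$, denote by $P^*\subset X$ the cone of functionals that are nonnegative on $P$. The following theorem of Dubovitskii and Milyutin is proved in \cite[Section~3]{DO}.

\begin{theorem}\label{DM}
Let $P_0,P_1\subset Y$ and $\Omega_0,\Omega_1\subset X$ be nonempty convex cones, and let $P_i^*$ be the norm closure of $\Omega_i$, $i=0,1$. Let $\Omega_1$ be open, and fix $x^0\in\Omega_1$. The cones $\Omega_0$ and $\Omega_1$ are disjoint if and only if, for every $\varepsilon>0$, there are $y_0\in P_0$ and $y_1\in P_1$ with
$$
\langle x^0,y_1\rangle=1,\qquad \|y_0+y_1\|<\varepsilon .
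$$
\end{theorem}

The cones $P_i$ need not be closed. We will take for $P_0$ a cone generated by smooth density matrices of finite rank.

\section{Representability criterion}\label{res}

We set $K(\rho,j)=+\infty$ unless $\sigma\in W^{1,2}$, $|j|^2/\rho\in L^1$, and the distribution $\curl j$ belongs to $\Hy$. Under these three conditions, (\ref{K}) is finite by the Sobolev inequality.

\begin{theorem}\label{crit}
There are absolute constants $c,C>0$ such that the following holds for all $N\ge1$, all $\rho\ge0$ with $\int\rho=N$, and all $j\in L^1(\R^3,\R^3)$.
\begin{itemize}
\item[(a)] Every ensemble with density $\rho$ and current $j$ has kinetic energy at least $cK(\rho,j)$.
\item[(b)] If $K(\rho,j)<\infty$, there is such an ensemble with kinetic energy at most $CK(\rho,j)$. It consists of Slater determinants with all spins up.
\item[(c)] If $K(\rho,j)<\infty$ and $N\ge2$, there is a wave function $\Psi$ satisfying (\ref{2}), (\ref{3}) and $T(\Psi)\le CK(\rho,j)$.
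\end{itemize}
\end{theorem}

Accordingly, we call a pair {\it representable} if $K(\rho,j)<\infty$.

\medskip
{\bf Some remarks.}

1. For $j=0$ we recover the condition $\sqrt\rho\in W^{1,2}$. For a fixed density, the representable currents form a linear space. The only link between $\rho$ and $j$ is the integrability of $|j|^2/\rho$.

2. Parts (a) and (b) also solve the ensemble problem for spinless fermions. Part (c) uses both spin states, and $\Psi$ is in general an infinite sum of determinants. We make no claim about representation by one determinant, which is a more restrictive requirement \cite{LS}.

\medskip
Now fix $\lambda\ge0$, and let $F(\rho,j)$ be the infimum of the expectation of $-\Delta+\lambda\sum_{k<l}|x_k-x_l|^{-1}$ over the ensembles with density $\rho$ and current $j$. The functional $F$ is convex. By Theorem~\ref{crit} and Hardy's inequality,
\begin{equation}\label{F}
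cK\le F\le C_{N,\lambda}(1+K).
\end{equation}
This estimate can replace a regularity assumption on the constraints (\ref{2}), (\ref{3}).

\begin{theorem}\label{mult}
For every representable pair $(\rho,j)$ there exist a function $u\in L^1(\rho\dd x)$ and vector functions $b\in L^2$, $A\in L^2(\rho\dd x)$, $M\in{\rm BMO}$ such that $(\rho,j)$ minimizes
$$
F(\rho',j')+\int u\rho'+\int b\cdot\nabla(\rho'/\sigma)+\int A\cdot j'+\langle M,\curl j'\rangle
$$
among all representable pairs $(\rho',j')$ with $\rho'\le\mbox{\rm const}\cdot\rho$.
\end{theorem}

Thus the scalar potential has the form $u-\sigma^{-1}\dv b$, the vector potential has the form $A+\curl M$, and no element of $(L^\infty)^*$ is needed. Theorem~\ref{mult} is only a multiplier rule: we do not assert that these potentials define a self-adjoint Hamiltonian. For the density alone, that stronger property is known in one dimension with distributional potentials \cite{SPR,Ca}. In $\R^3$, potentials from $L^{3/2}+L^\infty$ do not always suffice \cite{OA}.

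\section{Examples}\label{ex}

In this section $x=(x_1,x_2,x_3)\in\R^3$.

\subsection*{Example 1: integrable vorticity is not enough}

Let $\rho$ be a Gaussian. Take $\eta\in C_c^\infty(\R^3)$ equal to $1$ on the cube $(-1,1)^3$, and a nondecreasing absolutely continuous function $g$ with $g'$ supported in $[0,1/2]$. Consider the shear flow $j=\eta(x)g(x_1)e_2$. The integral in (\ref{K}) is finite, and
$$
\curl j=\eta g'e_3+g\nabla\eta\times e_2 .
$$
This function has compact support and zero integral. Its second term is bounded, and on the cube its third component equals $g'\ge0$. By (H3), the pair is representable if and only if $\int g'\log(2+g')<\infty$.

For $g'(t)=t^{-1}(\log t)^{-2}$ on $(0,1/2)$ this integral diverges. Hence no state of finite energy has these data, although the velocity $j/\rho$ is continuous, compactly supported, and has an integrable gradient.

\subsection*{Example 2: a vortex with arbitrary circulation}

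Let $r=(x_1^2+x_2^2)^{1/2}$, $0<s<1$ and $\alpha\ne0$. Set
$$
\rho=\eta^2r^{2s},\qquad j=\alpha\rho\,r^{-2}(-x_2,x_1,0),
$$
where $\eta\in C_c^\infty$, $\eta\ge0$, $\eta(0)>0$, and $\int\rho=N$. The velocity $a$ has circulation $2\pi\alpha$ around the axis, and $\int\rho|\nabla a|^2=\infty$.

On the other hand, $|\nabla\sigma|^2$, $|j|^2/\rho$ and $|\nabla j|$ are $O(r^{2s-2})$. So $\curl j$ is a compactly supported function with zero integral that lies in $L^p$ for $1<p<1/(1-s)$. By (H3), for $N\ge2$ the pair comes from a wave function, whether or not $\alpha$ is an integer.

\section{Proof of the criterion}\label{pr}

We begin with part (a) of Theorem~\ref{crit}. Let $\xi$ be the field (\ref{ens}). Then $\langle\xi,\nabla\xi\rangle=\sigma\nabla\sigma+ij$, and the Cauchy--Schwarz inequality gives $|\nabla\sigma|^2+|j|^2/\rho\le|\nabla\xi|^2$. The other two terms of (\ref{K}) are estimated by (\ref{curl}) and by the Lieb--Thirring inequality $\int\rho^{5/3}\le C\,T[\xi]$ for fermionic states \cite{LT}.

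In the rest of the section we assume $K(\rho,j)<\infty$ and write
$$
K_0=\|\nabla\sigma\|_2^2+\|j/\sigma\|_2^2+\|\curl j\|_{\Hy}>0 .
$$
Since $\sigma\in L^2\cap L^6$, we have $j\in L^1\cap L^{3/2}$.

\subsection{An estimate for vector potentials}

\begin{lemma}\label{main}
There is an absolute constant $C_1$ with the following property. If $A\in L^3(\R^3,\R^3)$ satisfies
\begin{equation}\label{hyp}
\Big|\int A\cdot j[\varphi]\Big|\le\|\nabla\varphi\|_2^2\qquad\forall\,\varphi\in C_c^\infty(\R^3,\C),
\end{equation}
then $|\int A\cdot j|\le C_1K_0$.
\end{lemma}

\Proof By density, (\ref{hyp}) holds for all $\varphi\in D$.

a) {\it Removal of the divergence.} For real $\theta\in C_c^\infty$ and $t>0$ we have
$$
j[\sigma e^{it\theta}]=t\rho\nabla\theta,\qquad
T[\sigma e^{it\theta}]=\|\nabla\sigma\|_2^2+t^2\|\sigma\nabla\theta\|_2^2 .
$$
Apply (\ref{hyp}) and (\ref{curl}), divide by $t$, and minimize over $t$. This gives
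\begin{equation}\label{grad}
\Big|\int A\cdot\rho\nabla\theta\Big|+\|\curl(\rho\nabla\theta)\|_{\Hy}\le C\|\nabla\sigma\|_2\|\sigma\nabla\theta\|_2 .
\end{equation}
Let $a_1$ be the orthogonal projection of $j/\rho$ onto the closure of these gradients $\nabla\theta$ in $L^2(\rho\dd x)$. Set $j_1=\rho a_1$ and $j_2=j-j_1$. Then $\dv j_2=0$ and $\|\sigma a_1\|_2\le\|j/\sigma\|_2$.

If $\nabla\theta_k\to a_1$ in $L^2(\rho\dd x)$, then $\rho\nabla\theta_k\to j_1$ in $L^1\cap L^{3/2}$. By (\ref{grad}), the curls form a Cauchy sequence in $\Hy$. Therefore
$$
\Big|\int A\cdot j_1\Big|\le CK_0,\qquad \|\curl j_2\|_{\Hy}\le CK_0 ,
$$
and it remains to prove that
\begin{equation}\label{goal}
\Big|\int A\cdot j_2\Big|\le C\|\curl j_2\|_{\Hy}.
\end{equation}

b) {\it A local estimate.} We claim that, for every ball $B$ of radius $r$ and $l=1,2,3$,
\begin{equation}\label{loc}
\Big|\int A_lf\Big|\le Cr^{3/2}\|\nabla f\|_2\qquad\forall\,f\in C_c^\infty(B,\R).
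\end{equation}
For real $g,h$, apply (\ref{hyp}) to $tg+ih/t$ and minimize over $t$. We get $|\int A\cdot j[g+ih]|\le2\|\nabla g\|_2\|\nabla h\|_2$.

Place the origin at the center of $B$, and let $x_l$ be the $l$-th coordinate. Take a real $\eta\in C_c^\infty(2B)$ with $\eta=1$ on $B$ and $|\nabla\eta|\le C/r$. Then
$$
j[\eta+ix_lf]-j[\eta x_l+if]=(x_l\nabla f+fe_l)-(x_l\nabla f-fe_l)=2fe_l .
$$
Here $\|\nabla\eta\|_2\le Cr^{1/2}$ and $\|\nabla(\eta x_l)\|_2\le Cr^{3/2}$. By the Poincar\'e inequality, $\|\nabla(x_lf)\|_2\le Cr\|\nabla f\|_2$. These bounds give (\ref{loc}).

c) {\it Reduction to smooth $A$.} From now on only (\ref{loc}) is used. For a cutoff function $\eta$, the Sobolev inequality gives
\begin{equation}\label{cut}
\|\nabla(\eta f)\|_2\le C(\|\eta\|_\infty+\|\nabla\eta\|_3)\|\nabla f\|_2,\qquad f\in D .
\end{equation}
The factor on the right is invariant under dilations of $\eta$. Hence $\eta(\cdot/R)A$ satisfies (\ref{loc}) uniformly in $R$, and so do its mollifications. These approximate $A$ in $L^3$, while $j_2\in L^{3/2}$. So we may assume that $A\in C_c^\infty$.

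Let $G=1/(4\pi|x|)$, $M=\curl(G*A)$ and $\psi=-\dv(G*A)$. Then $A=\curl M+\nabla\psi$, and $M,\psi$ are smooth and bounded together with their gradients. Since $j_2$ and $\curl j_2$ are integrable and $\dv j_2=0$, integration by parts gives $\int A\cdot j_2=\int M\cdot\curl j_2$. In view of (H2), it suffices to show that $\|m\|_{\rm BMO}\le C$ for each function $m=\partial_nG*A_l$.

d) {\it The mean oscillation.} Fix a ball $B$ of radius $r$ and place the origin at its center. Take a smooth partition of unity $(\eta_k)_{k\ge0}$ with $|\nabla\eta_k|\le C/(2^kr)$, where $\eta_0$ is supported in $4B$ and $\eta_k$, $k\ge1$, is supported in $\{2^kr\le|y|\le2^{k+2}r\}$. Then $m=\sum m_k$ with $m_k=\partial_nG*(\eta_kA_l)$.

For real $h\in C_c^\infty$, estimates (\ref{loc}) and (\ref{cut}) give
$$
\Big|\int m_0h\Big|=\Big|\int A_l\,\eta_0\,(\partial_nG*h)\Big|\le Cr^{3/2}\|\nabla(\partial_nG*h)\|_2\le Cr^{3/2}\|h\|_2 .
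$$
So $\|m_0\|_2\le Cr^{3/2}$, and the mean of $|m_0|$ over $B$ is at most $C$.

For $k\ge1$ and $x\in B$, apply (\ref{loc}) to the components of $y\mapsto\eta_k(y)\nabla\partial_nG(x-y)$. Their gradients are bounded by $C(2^kr)^{-4}$, whence $|\nabla m_k(x)|\le C(2^kr)^{-1}$. Thus the oscillation of $m_k$ on $B$ is at most $C2^{-k}$. Summing over $k$, we get $\|m\|_{\rm BMO}\le C$, and (\ref{goal}) follows. \ctd

\subsection{Approximate separation of the cones}

Let $Y=L^{3/2}(\R^3,\R^3)\times\R$, so that $X=L^3(\R^3,\R^3)\times\R$. Set $\Theta=C_1K_0$ and define two convex cones in $Y$:
\begin{align*}
P_0&=\{(j[\xi],t):\ \xi\in C_c^\infty(\R^3,\C^m),\ m\ge1,\ t\ge T[\xi]\},\\
P_1&=\{-s(j,\Theta):\ s\ge0\}.
\end{align*}
The first is convex because fields can be added as direct sums. In $X$ we take the cones
\begin{align*}
\Omega_0&=\Big\{(A,\alpha):\ \alpha\ge0,\ \ \alpha\|\nabla\varphi\|_2^2+\int A\cdot j[\varphi]\ge0\ \ \forall\,\varphi\in C_c^\infty\Big\},\\
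\Omega_1&=\Big\{(A,\alpha):\ \alpha\Theta+\int A\cdot j<0\Big\}.
\end{align*}
Then $P_0^*=\Omega_0$, the cone $\Omega_1$ is an open half-space, and $P_1^*$ is its closure.

The cones $\Omega_0$ and $\Omega_1$ are disjoint. Indeed, let $(A,\alpha)\in\Omega_0$. Since $j[\bar\varphi]=-j[\varphi]$, the function $A/\alpha'$ satisfies (\ref{hyp}) for every $\alpha'>\alpha$. Lemma~\ref{main} then gives $|\int A\cdot j|\le\alpha\Theta$.

Apply Theorem~\ref{DM} with $x^0=(0,-1/\Theta)$. The normalization condition means that $y_1=-(j,\Theta)$. We obtain smooth fields $\xi^k$, each with finitely many components, such that
\begin{equation}\label{app}
\|j[\xi^k]-j\|_{3/2}\to0,\qquad T[\xi^k]\le2\Theta .
\end{equation}

\subsection{Regular and singular parts of the multipliers}

The number of components of $\xi^k$ may tend to infinity, and part of the energy may be spread over more and more small components. We split this part off, as the biting lemma does for the multipliers in \cite{DO}.

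\begin{lemma}\label{limit}
There is a field $\xi$ with $j[\xi]=j$ and $T[\xi]\le2\Theta$.
\end{lemma}

\Proof Multiplication by a constant unitary matrix changes neither $j[\xi^k]$ nor $T[\xi^k]$. So we may assume that the components $\xi^k_n$ are orthogonal in $D$ and that their norms do not increase with $n$. We extend the list of components by zeros. Then
\begin{equation}\label{small}
\|\xi_n^k\|_D^2\le2\Theta/n .
\end{equation}
Along a diagonal subsequence, $\xi^k_n\to\xi_n$ weakly in $D$ for every $n$. By the Sobolev inequality and lower semicontinuity, $\xi=(\xi_n)$ is a field with values in $\ell^2$, and $T[\xi]\le2\Theta$.

Fix $A\in C_c^\infty(\R^3,\R^3)$. By the Rellich theorem, the map $\varphi\mapsto A\varphi$ is compact from $D$ to $L^2$. Hence $\int A\cdot j[\varphi]=\langle\varphi,S\varphi\rangle_D$ for a compact self-adjoint operator $S$. Consequently, for each $m$, the regular part converges:
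$$
\sum_{n\le m}\int A\cdot j[\xi^k_n]\ \to\ \sum_{n\le m}\int A\cdot j[\xi_n].
$$
Given $\delta>0$, write $S=S'+S''$, where $S'$ has finite rank and $\|S''\|\le\delta$. Orthogonality and (\ref{small}) give
$$
\Big|\sum_{n>m}\int A\cdot j[\xi^k_n]\Big|\le\frac{2\Theta}{m}\Tr|S'|+2\Theta\delta .
$$
So the current of the remaining part, tested against $A$, tends to zero as $m\to\infty$, uniformly in $k$. Together with (\ref{app}) this gives $\int A\cdot j[\xi]=\int A\cdot j$. \ctd

\subsection{Correction of the density}

The field of Lemma~\ref{limit} has the right current, but $|\xi|^2$ is unrelated to $\rho$. In particular, it need not vanish where $\rho$ does. Fix a smooth function $\chi\ge0$ with compact support in $(-1,1)$ such that $\sum_{k\in\mathbb Z}\chi(t-k)^2=1$. Note that $\chi=1$ near $0$.

\begin{lemma}\label{dens}
There is a field $\zeta\in W^{1,2}$ with
$$
|\zeta|^2=\rho,\qquad j[\zeta]=j,\qquad T[\zeta]\le CK_0,\qquad \|\gamma[\zeta]\|\ge N/2 .
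$$
\end{lemma}

\Proof a) Let $\xi:\R^3\to E$ be the field of Lemma~\ref{limit}. For an integer $m\ge1$ consider the rescaled Veronese map
$$
V_m:E\to E^{\otimes m},\qquad V_m(z)=m^{-1/2}|z|^{1-m}z^{\otimes m},\qquad V_m(0)=0 .
$$
Let $z=|z|U\ne0$. Write an increment as $h=(\alpha+i\beta)U+h^\perp$, with real $\alpha,\beta$ and $\langle U,h^\perp\rangle=0$. Then
$$
\sqrt m\,V_m'(z)h=(\alpha+im\beta)U^{\otimes m}+\sum_{l=1}^mU^{\otimes(l-1)}\otimes h^\perp\otimes U^{\otimes(m-l)} .
$$
All the terms on the right are mutually orthogonal. Hence
$$
|V_m'(z)h|^2=\frac{\alpha^2}m+m\beta^2+|h^\perp|^2,\qquad
\im\langle V_m(z),V_m'(z)h\rangle=|z|\beta=\im\langle z,h\rangle .
$$
Therefore, on the set $\{\xi\ne0\}$,
\begin{equation}\label{ver}
|V_m(\xi)|^2=\frac{|\xi|^2}m,\qquad j[V_m(\xi)]=j,\qquad
|\nabla V_m(\xi)|^2\le|\nabla\xi|^2+\frac{m|j|^2}{|\xi|^2}.
\end{equation}

b) Now we let $m$ depend on the point. On the set $Q=\{\xi\ne0,\ \sigma>0\}$ put $\tau=\log_2(4|\xi|^2/\rho)$. Set $\chi_k=\chi(\tau-k)$ for $k\ge1$, and $\chi_0=\chi(\max(\tau,0))$. Then $\sum_{k\ge0}\chi_k^2=1$ on $Q$. Define
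$$
w_k=\chi_kV_{2^k}(\xi)\ \mbox{ on }Q,\qquad w_k=0\ \mbox{ outside }Q .
$$
Each $w_k$ is a function of the pair $(\xi,\sigma)$ to which Lemma~\ref{chain} applies. Indeed, away from the origin this function vanishes near $\{\sigma=0\}$. Near $\{\xi=0\}$ it vanishes if $k\ge1$ and equals $\xi$ if $k=0$.

At each point of $Q$, at most two indices $k$ contribute to $w=(w_k)_{k\ge0}$ and to its gradient. They satisfy $\tau<k+1$, and also $\tau>k-1$ if $k\ge1$. In other words,
\begin{equation}\label{supp}
\frac{|\xi|^2}{2^k}\le\frac\rho2\quad(k\ge0),\qquad
\frac{2^k}{|\xi|^2}\le\frac8\rho\quad(k\ge1).
\end{equation}
From (\ref{ver}) and (\ref{supp}) we get $|w|^2\le\rho/2$. The $\chi_k$ are real, so $j[w]=\sum\chi_k^2\,j=j$ on $Q$. Outside $Q$ both currents vanish.

For the contributing indices, (\ref{ver}), (\ref{supp}) and the identity $V_1(\xi)=\xi$ also give
$$
|\nabla V_{2^k}(\xi)|^2\le|\nabla\xi|^2+8|j|^2/\rho ,
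$$
$$
|\nabla\chi_k|^2|V_{2^k}(\xi)|^2\le C\Big(\frac{|\nabla\xi|^2}{|\xi|^2}+\frac{|\nabla\sigma|^2}{\rho}\Big)\frac{|\xi|^2}{2^k}\le C(|\nabla\xi|^2+|\nabla\sigma|^2).
$$
Consequently, $w\in W^{1,2}$ and $T[w]\le CK_0$.

c) Set $s=(\rho-|w|^2)^{1/2}\ge\sigma/\sqrt2$. By Lemma~\ref{chain}, $s\in W^{1,2}$ and $|\nabla s|\le\sqrt2\,|\nabla\sigma|+|\nabla w|$. A real function has no current, so $\zeta=(s,w)$ has the first three properties. Finally, $\gamma[\zeta]\ge\gamma[s]$ and $\|\gamma[s]\|=\int s^2\ge N/2$. \ctd

\subsection{The Pauli principle}

\begin{lemma}\label{pauli}
There is a field $\hat\zeta\in W^{1,2}$ with
$$
|\hat\zeta|^2=\rho,\qquad j[\hat\zeta]=j,\qquad T[\hat\zeta]\le CK(\rho,j),\qquad \|\gamma[\hat\zeta]\|\le1 .
$$
\end{lemma}

\Proof For $k\in\mathbb Z$ set $\eta_k=\chi(\log_2\rho-k)$, with $\eta_k=0$ where $\rho=0$. Let $B_k\subset\R^3$ be the ball centered at the origin with volume $|B_k|=(2\pi)^32^{k+1}$. Define $\hat\zeta=(\hat\zeta_k)_{k\in\mathbb Z}$, where $\hat\zeta_k(x)$ is the square integrable function
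$$
B_k\ni p\ \mapsto\ |B_k|^{-1/2}e^{ip\cdot x}\eta_k(x)\zeta(x).
$$
The mean of $p$ over $B_k$ is zero. Hence $|\hat\zeta_k|^2=\eta_k^2\rho$, $j[\hat\zeta_k]=\eta_k^2j$, and
$$
|\nabla\hat\zeta_k|^2\le|\nabla(\eta_k\zeta)|^2+C\,2^{2k/3}\eta_k^2\rho .
$$
Only the indices with $2^{k-1}<\rho<2^{k+1}$ contribute, and $\sigma|\nabla\eta_k|\le C|\nabla\sigma|$. Summation over $k$ gives the first three properties. By the Plancherel theorem, for $f\in L^2$,
$$
\langle f,\gamma[\hat\zeta]f\rangle=\sum_k\frac1{|B_k|}\int_{B_k}\Big|\int e^{ip\cdot x}\bar f\eta_k\zeta\dd x\Big|^2\dd p
\le\sum_k2^{-k-1}\int|f|^2\eta_k^2\rho\le\|f\|_2^2 .
$$
This is the fourth property. \ctd

\subsection{Construction of the $N$-electron state}

$1^\circ$. Suppose that numbers $\nu_n\in(0,1]$ have an integer sum $m$. Then there is a probability distribution $(p_S)$ on the $m$-element sets of indices with
\begin{equation}\label{marg}
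\sum_{S\ni n}p_S=\nu_n\quad\mbox{for all }n .
\end{equation}
To see this, tile $[0,m)$ by consecutive half-open intervals of lengths $\nu_n$. Take $t$ uniformly distributed in $[0,1)$, and let $S$ list the intervals that contain the points $t,t+1,\dots,t+m-1$.

\smallskip
$2^\circ$. The operator $\gamma_0=\gamma[\hat\zeta]$ has trace $N$, and its nonzero eigenvalues $\nu_n$ lie in $(0,1]$. Let $\varphi_n$ be corresponding orthonormal eigenfunctions, and apply $1^\circ$ with $m=N$. Give the weight $p_S$ to the Slater determinant of the orbitals $\varphi_n\!\uparrow$, $n\in S$. By (\ref{marg}), this ensemble has the density matrix $\gamma_0$. In view of Section~\ref{fields} and Lemma~\ref{pauli}, part (b) follows.

\smallskip
$3^\circ$. Let $N=2m+\epsilon\ge2$, where $\epsilon\in\{0,1\}$. All the operators $\gamma_t=(1-t)\gamma_0+t\gamma[\zeta]$, $0\le t\le1$, have density $\rho$, current $j$, and kinetic energy at most $CK(\rho,j)$. Lemmas~\ref{dens} and~\ref{pauli} give $\|\gamma_0\|\le1\le\|\gamma_1\|$. Hence $\|\gamma_t\|=1$ for some $t$, and this $\gamma_t$ has the eigenvalue $1$. So we can write
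$$
\gamma_t=\epsilon\,|\varphi_0\rangle\langle\varphi_0|+\sum_{n\ge1}2\nu_n|\varphi_n\rangle\langle\varphi_n|,\qquad 0<\nu_n\le\tfrac12,\quad\sum_n\nu_n=m,
$$
with new orthonormal functions $\varphi_n$. Take $(p_S)$ from $1^\circ$. Let $\Psi_S$ be the Slater determinant of the orbitals $\varphi_n\!\uparrow$ and $\varphi_n\!\downarrow$, $n\in S$, together with $\varphi_0\!\uparrow$ if $\epsilon=1$. Set
$$
\Psi=\sum_S\sqrt{p_S}\,\Psi_S .
$$
Two distinct determinants in this sum differ in at least two orbitals. Therefore $\|\Psi\|_2=1$, and the one-particle density matrix of $\Psi$ contains no cross terms. By (\ref{marg}), its sum over the spin equals $\gamma_t$. Thus $T(\Psi)=\Tr(-\Delta\gamma_t)\le CK(\rho,j)$, and $\Psi$ satisfies (\ref{2}) and (\ref{3}). This gives part (c) and ends the proof of Theorem~\ref{crit}. \ctd

\section{Proof of the multiplier rule}\label{mr}

$1^\circ$. Introduce the normed spaces
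\begin{align*}
Z&=\Big\{f\in L^\infty(\rho\dd x):\ f\sigma\in W^{1,2},\ \int f\rho=0\Big\},&\|f\|&=\|f\|_\infty+\|\nabla(f\sigma)\|_2,\\
J&=\{q:\ |q|^2/\rho\in L^1,\ \curl q\in\Hy\},&\|q\|&=\|q/\sigma\|_2+\|\curl q\|_{\Hy}.
\end{align*}
By Lemma~\ref{chain}, every competitor in Theorem~\ref{mult} has the form $((1+f)\rho,\,j+q)$ with $f\in Z$ and $q\in J$. By the same lemma and (\ref{F}), the convex function $F((1+f)\rho,\,j+q)$ is bounded near the origin of $Z\times J$. Hence there are continuous linear functionals $\ell_1,\ell_2$ such that
\begin{equation}\label{sub}
F((1+f)\rho,\,j+q)\ge F(\rho,j)+\ell_1(f)+\ell_2(q).
\end{equation}
The Hahn--Banach theorem and (H2) give $-\ell_2(q)=\int A\cdot q+\langle M,\curl q\rangle$, with $A$ and $M$ as required.

The map $f\mapsto(f,\nabla(f\sigma))$ identifies $Z$ with a weakly* closed subspace of the dual of the separable space $L^1(\rho\dd x)\times L^2$. We will show that $\ell_1$ is sequentially weakly* continuous. The Krein--\v Smulian theorem then gives $-\ell_1(f)=\int uf\rho+\int b\cdot\nabla(f\sigma)$, and (\ref{sub}) becomes the assertion of the theorem.

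\smallskip
$2^\circ$. Suppose that this continuity fails. After a rescaling, we get $f_n\to0$ weakly* in $Z$ with $|f_n|\le1/2$ and $\ell_1(f_n)\ge\delta>0$. Passing to convex combinations and to a subsequence, we may assume that $f_n\sigma\to0$ in $W^{1,2}$ and a.e. Set $\rho_n=(1+f_n)\rho$. By (\ref{sub}),
\begin{equation}\label{gap}
F(\rho_n,j)\ge F(\rho,j)+\delta .
\end{equation}

Fix $t\in(0,1)$ and an ensemble for $(\rho,j)$ with energy at most $F(\rho,j)+t$. Write it as one function $\Psi=(\sqrt{p_\nu}\,\Psi_\nu)_\nu$. Let $h_n=\max(-f_n\sigma,0)$ and
$$
\Psi_n=\Psi\prod_{l=1}^N\Big(1-\frac{h_n}{\sigma}(x_l)\Big).
$$
Then $\Psi_n\to\Psi$ in $W^{1,2}$. Indeed, for a field $\xi$ with $|\xi|\le\sigma$, Lemma~\ref{chain} gives
$$
|\nabla(h_n\xi/\sigma)|\le|\nabla h_n|+(h_n/\sigma)(|\nabla\sigma|+|\nabla\xi|).
$$
We apply this in one variable after another. The right hand side tends to zero in $L^2$, because $h_n\to0$ in $W^{1,2}$ and $h_n/\sigma$ is bounded and tends to zero a.e. The derivatives in the other variables are merely multiplied by $h_n/\sigma$.

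\smallskip
$3^\circ$. Let $\tilde\rho_n,\tilde\jmath_n$ be the density and the current of the unnormalized ensemble $\Psi_n$. Then $\tilde\rho_n\le\min(\rho,\rho_n)$. By Lemma~\ref{chain}, both $\sqrt{\tilde\rho_n}$ and $\sqrt{\rho_n}$ tend to $\sigma$ in $W^{1,2}$. Moreover, $\tilde\jmath_n\to j$ in $J$, by dominated convergence and (H1). Consider the remainders
$$
r_n=\rho_n-(1-t)\tilde\rho_n\ge t\rho/2,\qquad q_n=j-(1-t)\tilde\jmath_n,\qquad t_n=\frac1N\int r_n\to t .
$$
We have $\sqrt{r_n}\to\sqrt t\,\sigma$ in $W^{1,2}$ and $q_n\to tj$ in $J$. Hence $\limsup K(r_n/t_n,q_n/t_n)\le2K(\rho,j)$.

Now combine $\sqrt{1-t}\,\Psi_n$ with an ensemble for $(r_n/t_n,q_n/t_n)$, taken with the weight $t_n$. The result is a normalized ensemble for $(\rho_n,j)$. By (\ref{F}),
$$
\limsup_nF(\rho_n,j)\le F(\rho,j)+t+t\,C_{N,\lambda}\big(1+2K(\rho,j)\big).
$$
For small $t$ this contradicts (\ref{gap}), and Theorem~\ref{mult} follows. \ctd

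\end{document}
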